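\documentclass[a4paper,11pt]{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\sT}{\mathsf{T}}
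\newcommand{\sY}{\mathsf{Y}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\CT}{CT}

\begin{document}
\title[Twisted Littlewood identities]
{Twisted Littlewood identities for spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the integral of a Macdonald polynomial against the $q,t$-density
of an arbitrary twisted form of a smooth affine spherical variety with
connected generic Borel stabiliser. The answer is a ramified Igusa zeta
function times a finite product of binomials, whose exponents run through
arithmetic progressions. Sums over partitions with empty $2$-core arise from a
quadratic twist of the Cauchy identity, and triality gives a cubic Littlewood
identity of type $\mathrm{G}_2$.
\end{abstract}

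\maketitle

\section{Introduction}
The Cauchy identity for the Macdonald polynomials $P_\la(x)=P_\la(x;q,t)$ is
\cite[\S VI.4]{Macdonald95}
\begin{equation}\label{Eq_Cauchy}
\sum_\la\prod_{\square\in\la}\frac{1-q^at^{l+1}}{1-q^{a+1}t^l}\,
P_\la(x)P_\la(y)=\prod_{i,j}\frac{(tx_iy_j;q)_\infty}{(x_iy_j;q)_\infty},
\end{equation}
where $a$ and $l$ are the arm and leg lengths of a box and
$(x;q)_n:=\prod_{k=0}^{n-1}(1-xq^k)$. Lee, Rains and Warnaar \cite{LRW20}
conjectured a Littlewood identity which keeps half of these factors:
\begin{multline}\label{Eq_LRW}
\sum_{2\text{-core}(\la)=0}\ \prod_{i\geq1}(q^{-\la_i}t^i)^{d_i}\,
\frac{\prod_{a+l\text{ even}}(1-q^at^{l+1})}
{\prod_{a+l\text{ odd}}(1-q^{a+1}t^l)}\,P_\la(x)\\
=\prod_i\frac{(tx_i^2;q^2)_\infty}{(x_i^2;q^2)_\infty}
\prod_{i<j}\frac{(tx_ix_j;q)_\infty}{(x_ix_j;q)_\infty}.
\end{multline}
Here $d_i$ is the sum of $(-1)^{a+l}$ over row $i$. Albion \cite{Albion21}
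proved \eqref{Eq_LRW} for $t=q$, together with a companion identity, bounded
versions and two vanishing integrals. Other integrals mixing the bases $q$ and
$q^2$ are due to Rains and Vazirani \cite{Rains05,RV07}; for their relation to
Littlewood identities see \cite{RW21}.

We show that \eqref{Eq_LRW} is a twisted form of \eqref{Eq_Cauchy}, just as
Hermitian matrices are a twisted form of all matrices, and we determine the
effect of such twisting in general: for any root system, for automorphisms of
any finite order, and for Littlewood identities and vanishing integrals alike.

Let $G$ be a connected complex reductive group and $\sigma$ an automorphism
which preserves a pinning with Borel subgroup $B$ and torus $T$. Let
$H\subseteq G$ be a $\sigma$-stable connected reductive subgroup and $V$ an
$H$-module with a compatible action of $\sigma$. We suppose that $\sigma^r=1$
and that a $\sigma$-fixed central cocharacter of $H$ has only positive weights
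on $V$. (The latter can be arranged by adjoining the scalars to $G$ and $H$.)
Our one serious hypothesis is that
\begin{equation}\label{Eq_hyp}
\text{$H$ has an open orbit on $M:=V\times G/B$, with connected stabiliser.}
\end{equation}
Equivalently, $X:=G\times_HV$ is spherical and its generic $B$-stabiliser is
connected. Every smooth affine spherical variety is a homogeneous vector
bundle, and the connectedness condition is familiar from relative Langlands
duality \cite{BZSV24}.

Put $\omega:=\exp(2\pi\mathrm{i}/r)$, $G_0:=(G^\sigma)^\circ$ and
$H_0:=(H^\sigma)^\circ$, and write $V_k$ for the $\omega^k$-eigenspace of
$\sigma$ on $V$. Define
\[
\Omega(V):=\prod_{k\geq0}\prod_\mu\frac{1-tq^ke^\mu}{1-q^ke^\mu},\qquad
\ip{f}_H:=\frac{\CT(f/\Omega(\mathfrak h))}{\CT(1/\Omega(\mathfrak h))},
\]
where $\mu$ runs over the nonzero weights of $H_0$ on $V_k$, and $\CT$ is the
constant term. The Macdonald polynomials $P_\la$, indexed by the dominant
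weights of $G_0$, are the monic orthogonal polynomials for $\ip{f\bar g}_G$
\cite{Macdonald03}. Our subject is the coefficient
\[
b_\la:=\frac{\ip{P_\la\,\Omega(V)}_H}{\ip{P_\la\bar P_\la}_G},
\]
with $\Omega(V)$ expanded in positive powers of the $e^\mu$. For $H=G$ it
gives the Littlewood identity $\overline{\Omega(V)}=\sum_\la b_\la P_\la$, and
for $V=0$ it is a vanishing integral.

The answer is stated in terms of arcs. Let $\cL_\la:=G\times^B\C_\la$, and let
$\La$ be the lattice of weights $\la$ for which $\cL_\la^{-1}$ has a nonzero
$H$-invariant rational section $f_\la$ on $M$. Set $\fa:=\La^\sigma\otimes\Q$,
and let $\cC\subseteq\fa$ be the cone spanned by those $\la\in\La^\sigma$ for
which $f_\la$ is regular. We regard weights of $G_0$ as $\sigma$-invariant
rational weights of $T$. The valuation of an arc $x\in M(\C[[z]])$ is defined
by $\ip{\val x,\la}:=\ord_zf_\la(x)$. Volumes of sets of arcs are motivic,
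computed from
\[
\chi(Z,\cE):=\sum_{i,p}(-1)^i\dim\operatorname{Gr}^p_FH^i_c(Z,\cE)\,t^{-p}
\]
for local systems $\cE$ with finite monodromy. Thus $1/t$ plays the part of
the size of the residue field.

We need two generating functions, neither of which involves $q$. The first is
an integral over \emph{twisted} arcs, those with $x(\omega z)=\sigma x(z)$. If
$\la\in\fa$ is a weight of $G_0$ and $m\la\in\La$, then the $m$th roots of the
leading coefficient of $f_{m\la}(x)$ make $\cL_\la$ into a local system
$\cE_\la$. Put
\[
\zeta_\la(y):=\sum_\theta y^\theta\,
\frac{\vol(\text{twisted arcs of valuation $\theta$},\ \cE_\la)}
{\vol(\text{twisted arcs})}.
\]
This depends only on $\la$ modulo $\La^\sigma$, so there are finitely many such
functions. For the second, let $M_\theta$ be the set of \emph{all} arcs with
$(1+\sigma+\dots+\sigma^{r-1})\val x=\theta$. It is stable under $\sigma$, and
we refine its volume by marking the $\omega^i$-eigenspace of $(\sigma^{-1})^*$
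on cohomology with $s^i$, where $s^r=1$. Integers $e(i,j,\theta)$, for
$i\in\Z/r$ and $j\geq1$, are then uniquely defined by
\begin{equation}\label{Eq_Z}
\bZ:=\sum_\theta y^\theta\,\frac{\vol M_\theta}{\vol M_0}
=\prod_{i,j,\theta}(1-s^it^jy^\theta)^{-e(i,j,\theta)}.
\end{equation}
By $y=q^\la$ we mean the substitution $y^\theta\mapsto q^{\ip{\theta,\la}}$.

\begin{theorem}\label{Thm}
Only finitely many of the $e(i,j,\theta)$ are nonzero. If $\la\notin\cC$ then
$b_\la=0$, and if $\la\in\cC$ then
\begin{equation}\label{Eq_main}
b_\la=\zeta_\la(q^\la)\prod_{i,j,\theta}\
\prod_{\substack{0<k\leq\ip{\theta,\la}\\k\equiv i\ (\mathrm{mod}\ r)}}
\bigg(\frac{1-q^kt^j}{1-q^kt^{j-1}}\bigg)^{e(i,j,\theta)}.
\end{equation}
\end{theorem}

So twisting distributes the factors of the untwisted coefficient among residue
classes, according to the eigenvalues of $\sigma$. Conditions such as
$2\text{-core}(\la)=0$ record the vanishing of the character integral
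$\zeta_\la$. We do not claim that $\zeta_\la$ always factorises. It is,
however, independent of $q$, and hence, once $\bZ$ is known, a twisted identity
follows from its case $t=q$. In Subsection~\ref{Sec_2core} we illustrate this
by passing from Albion's theorem to \eqref{Eq_LRW}.

Nothing restricts us to $r=2$. Let $P_\la$ now be the Macdonald polynomials of
type $\mathrm{G}_2$ for the density
\[
\prod_{\alpha\text{ short}}\frac{(e^\alpha;q)_\infty}{(te^\alpha;q)_\infty}
\prod_{\alpha\text{ long}}\frac{(e^\alpha;q^3)_\infty}{(te^\alpha;q^3)_\infty},
\]
and let $\varpi$ be the highest short root. Triality on
$\mathrm{Spin}_8/\mathrm{G}_2$ gives the following, where
$(x_1,\dots,x_k;q)_\infty$ abbreviates a product.

\begin{corollary}\label{Cor}
As formal power series in $q$,
\begin{multline*}
\sum_{n\geq0}q^n\,
\frac{(t;q)_n\,(qt^3;q)_{2n}\,(t^4;q^3)_n}
{(q;q)_n\,(t^4;q)_{2n}\,(q^3t^3;q^3)_n}\,P_{n\varpi}\\
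=\frac{(qt,q^2t,qt^3,q^2t^3;q^3)_\infty}{(q,q^2,qt^4,q^2t^4;q^3)_\infty}
\prod_{\alpha\textup{ short}}
\frac{(qte^\alpha,q^2te^\alpha;q^3)_\infty}
{(qe^\alpha,q^2e^\alpha;q^3)_\infty}.
\end{multline*}
\end{corollary}

The closest predecessors of the theorem are $p$-adic. Product formulae of the
kind \eqref{Eq_Z} were found by Hironaka for Hermitian forms
\cite{Hironaka99}, and for split groups, under further assumptions, by
Sakellaridis \cite{Sak13} and Sakellaridis--Wang \cite{SW22}. Our proof
borrows several ideas. Macdonald polynomials were related to differential
forms on mapping spaces in \cite{BFS14}, and Hecke operators to motivic Chern
classes in \cite{AMSS19}. The classes twisted by fractional line bundles, and
their Hecke operators, are those of Koncki and Weber \cite{KW21,KW23}.
Obtaining a difference equation by moving a slope across walls goes back to
Okounkov and Smirnov \cite{OS22}. Section~\ref{Sec_van} adapts the method of
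Casselman and Shalika \cite{CS80}, and Section~\ref{Sec_wall} uses a version
of the Zastava spaces of \cite{BFGM02,SW22}.

In Section~\ref{Sec_pre} we attach a linear functional to each family of
twisted loops and extend the nonsymmetric Macdonald polynomials to rational
weights. In Section~\ref{Sec_van} all such functionals are reduced to finitely
many. In Section~\ref{Sec_wall} we move the weight from $0$ to $\la$, compute
the jump at each wall, and so prove Theorem~\ref{Thm}. The two examples are
worked out in Section~\ref{Sec_ex}.

\section{Twisted loops and Macdonald polynomials}\label{Sec_pre}
\subsection{Twisted loops}
For a variety $Y$ with an action of $\sigma$ let
$LY\subseteq Y(\C((z)))$ and $L^+Y\subseteq Y(\C[[z]])$ consist of the points
with $x(\omega z)=\sigma x(z)$; for twisted loop groups see \cite{PR08}. The
group $\Gm$ acts by loop rotation, so that $z^kV_k$ has weight $q^k$. We
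replace this group by finite covers without comment, and work over
$\K:=\bigcup_m\Q(q^{1/m})((t))$.

Let $S:=(T^\sigma)^\circ$, with character lattice $P$ and Weyl group $W$, and
let $S_H$ be a maximal torus of $H_0$. Let $I\subset L^+G$ and
$I_H\subset L^+H$ be Iwahori subgroups, the first being the standard one. Put
$B^+:=I\cap LB$ and $\Fl:=LG/I$. The line bundles $\cL_\mu$, $\mu\in P$,
extend to $\Fl$. The letter $\nu$ always denotes $r$ times a dominant
cocharacter of $S$, so that $z^\nu\in LG$. The nonempty fibres of the map
\[
LV\times LG\to LX,\qquad(v,g)\mapsto g^{-1}v,
\]
are the orbits of $LH$. We also view $f_\la$ as a rational function on $X$,
so that $\val(z^\nu x)=\val x-\nu$.

Replace $G$ by $G\times\Gm$ and $H$ by the graph of $\det_V$. This changes
neither $M$ nor $b_\la$, and only adds a variable to $\bZ$. We may therefore
assume that $\det_V$ extends to a $\sigma$-invariant character of $G$. Then $X$
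has a nowhere vanishing $G$-eigenform of top degree, and
$\delta(g):=\frac1r\ord_z\det_V(g)$ is a locally constant function on $\Fl$.
For $h\in LH$ it equals the relative dimension $\dim(L^+V/hL^+V)$.

The open $B$-orbit $X^\circ\subseteq X$ is the nonvanishing locus of a
$\sigma$-invariant $f_\la$. The local structure theorem \cite{BLV86}, applied
to this function, gives a $\sigma$-equivariant isomorphism
$X^\circ\cong U\times A$. Here $U$ is the unipotent radical of a standard
parabolic subgroup and $A\cong T/T_0$ is a $T$-orbit. By \eqref{Eq_hyp} the
group $T_0$ is connected. The cone $\cC$ consists of dominant weights, has
nonempty interior $\cC^\circ$ in $\fa$, and is cut out by the valuations of the
$B$-stable prime divisors of $X$. The letter $\eps$ always denotes a
sufficiently small element of $\cC^\circ$.

\subsection{Families}
We extend $\ip{\cdot}_H$ to all Laurent polynomials on $S_H$ as the normalised
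constant term against Cherednik's density
$\prod_{\alpha>0}(1-e^\alpha)/(1-te^\alpha)$, the product being over the
positive real affine roots. We do the same for $G$. By
\cite[Ch.~5]{Macdonald03} the values on monomials lie in
$\Q(q,t)\cap\Z[[q,t]]$, the functional is invariant under the elements of
length zero of the extended affine Weyl group, and
\begin{equation}\label{Eq_inv}
\Big\langle(1+s_\alpha)\Big(\frac{1-te^{-\alpha}}{1-e^{-\alpha}}f\Big)
\Big\rangle_H=(1+t)\ip{f}_H
\end{equation}
for each simple affine root $\alpha$.

Let $\ka\in P\otimes\Q$. A \emph{family of type $\ka$} is a variety $Z$ with an
action of $I_H\rtimes\Gm$ and the following equivariant data:
\begin{itemize}
\item a map $Z\to(V'/V'')\times\Fl$, where $V'\supseteq V''$ are stable
lattices in $LV$;
\item a line bundle $\cN$ with an isomorphism $\cN^m\cong\cL_{m\ka}$ for some
$m\geq1$.
\end{itemize}
We identify $Z$ with its pullback under shrinking $V''$, and think of it as
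lying over $LV\times\Fl$. Replacing $\cN$ by $\cN\otimes\cL_\mu$ makes it a
family of type $\ka+\mu$, for any $\mu\in P$.

If $Z$ is smooth, embed it equivariantly in a smooth variety $\bar Z$, proper
over $(V'/V'')\times\Fl$, with simple normal crossing boundary $\partial$. Let
$\bar\cN$ be the largest extension of $\cN$ with
$\bar\cN^m\subseteq\cL_{m\ka}(-\partial)$, and put
\[
[Z](e^\ka):=\sum_p(-t)^{-p}\,
\chi_{S_H\times\Gm}\big(\bar Z,\Omega^p(\log\partial)\otimes\bar\cN\big).
\]
The Euler characteristic is defined by localisation and is expanded in positive
powers of the weights of $V$. This is the integral of a twisted motivic Chern
class \cite{KW21}. Up to a constant factor it is a weight component of the
ordinary equivariant class of $\cN$ minus its zero section. Hence, by
\cite[\S2]{FRW18}, it is independent of $\bar Z$ and additive under
stratification, which defines it for all $Z$. Set
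\[
\ip{Z}(f):=\Big\langle t^{\dim(L^+V/V'')-\delta}
\prod_w\frac{1-tw}{1-w}\;[Z](f)\Big\rangle_H,\qquad f\in e^\ka\K[P],
\]
where $w$ runs over the weights of $V''$. Only the terms of degree zero under
the central cocharacter contribute, and the result does not depend on the
lattices. Finally, put $\codim Z:=\dim(L^+V/V'')-\delta-\dim Z$ and
$\vol(Z,\cE):=t^{\dim(L^+V/V'')-\delta}\chi(Z,\cE)$.

\begin{lemma}\label{Lem_basic}
The following hold.
\begin{enumerate}
\item $\ord_t\ip{Z}(e^\ka)\geq\codim Z$.
\item If $\ka=0$, so that $\cN$ is a local system, then
$\ip{Z}(1)=\vol(Z,\cN)$.
\item Let $\Sigma$ be an extension of a diagonalisable group by a unipotent
one, $Z'\to Z$ an equivariant $\Sigma$-torsor, and $F$ a $\Sigma$-variety with
an equivariant rank-one local system $\cE$ of finite order. Then
\[
[Z'\times^\Sigma F,\cN\otimes\cE]=\sum_\psi\chi(F,\cE)^\psi\,[Z,\cN\otimes\psi],
\]
where $\psi$ runs over the characters of $\pi_0(\Sigma)$.
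\item Let $w$ lie in the extended affine Weyl group of $LH$, put
$I_w:=I_H\cap w^{-1}I_Hw$, and let $Q$ be a family for the group $I_w$ in place
of $I_H$. Then
$\ip{I_H\times^{I_w}Q}=\ip{I_H\times^{wI_ww^{-1}}wQ}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear from the definition.

For (2), compactify $V'/V''$ to a projective space. The Euler characteristic
becomes the constant $\chi(Z,\cN)$, since a torus acts trivially on cohomology.
By the limit formula for Bia{\l}ynicki-Birula cells \cite[\S4]{FRW18}, the
fixed points at infinity contribute only terms of positive degree, because
their cells lie at infinity.

For (3), stratify $Z$ into affine pieces stable under $S_H\times\Gm$. On each
of them the torsor reduces equivariantly to a diagonalisable group
$\Sigma_d^\circ\times\pi_0(\Sigma)$. After refining the stratification the
$\Sigma_d^\circ$-part is trivial, with $S_H\times\Gm$ acting through a
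homomorphism. The bundle is then $(Z''\times F)/\pi_0(\Sigma)$ for a Galois
cover $Z''$. Classes multiply on products, the class of a free quotient is the
invariant part, and tori act trivially on the cohomology of $F$.

For (4), follow a reduced word of $w$. An element of length zero preserves
$\ip{\cdot}$, by the choice of $\delta$. If $\cP_\alpha$ is a minimal
parahoric subgroup, localisation on $\cP_\alpha/I_H$ and \eqref{Eq_inv} give
$\ip{\cP_\alpha\times^{I_H}Z}=(1+t^{-1})\ip{Z}$. The two families which differ
by the letter $s_\alpha$ induce to the same $\cP_\alpha$-variety, so their
functionals agree.
\end{proof}

\subsection{Macdonald polynomials of rational weight}
For $w$ in the extended affine Weyl group of $LG$, let $Z*w$ consist of the
points of $Z$ together with a second flag in relative position $w$ to the
first. It is a family by means of the second flag, with the same root $\cN$.
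We count it with the weight $t^{\ell(w)+\delta(w)}$, so that volume is
preserved. We abbreviate $Z*z^{-\nu}$ to $Z*\nu$.

For a simple reflection, $Z*s_\alpha$ is compactified by a
$\mathbb{P}^1$-bundle over $\bar Z$ with one new boundary section. Localisation
along the fibres gives $\ip{Z*s_\alpha}(f)=\ip{Z}(\sT_\alpha f)$, where
\begin{equation}\label{Eq_T}
\sT_\alpha e^\ka=e^{s_\alpha\ka}\bigg(t+(1-t)
\frac{1-e^{(\lfloor n\rfloor+1)\alpha}}{1-e^\alpha}\bigg),
\qquad n:=\ip{\ka,\alpha^\vee};
\end{equation}
compare \cite{KW23}. Elements of length zero act by substitution. The product
$\sT_w$ along a reduced word computes the twisted class of the Schubert cell,
so does not depend on the word. In particular the operators
$\sY^\nu:=\sT_{z^{-\nu}}$ commute and $\ip{Z*\nu}(f)=\ip{Z}(\sY^\nu f)$.

Let $(f,g):=\ip{fg^*}_G$ for $f,g\in e^\ka\Q(q,t)[P]$, where $*$ inverts $q$,
$t$ and the $e^\mu$. For integral $n$ the operator \eqref{Eq_T} is the usual
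Demazure--Lusztig operator, which is unitary for this form
\cite[\S5.1]{Macdonald03}. In general it is that operator multiplied on both
sides by $e^{(\lfloor n\rfloor-n)\alpha/2}$, so it is still unitary.

For $\mu\in\ka+P$ write $\mu\prec\ka$ if $\mu$ lies in the convex hull of
$W\ka$ but not in $W\ka$, or if $\mu\in W\ka$ is below $\ka$ in dominance order.

\begin{lemma}\label{Lem_E}
For each $\ka$ there is a unique $E_\ka=e^\ka+\sum_{\mu\prec\ka}c_\mu e^\mu$
such that
\[
\sY^\nu E_\ka=q^{-\ip{\nu,\ka}}t^{n(\nu,\ka)}E_\ka,
\qquad0\leq n(\nu,\ka)\leq\ell(z^\nu).
\]
For regular $\nu$ we have $n(\nu,\ka)=0$ if and only if $\ka$ is dominant. The
$E_\ka$ are orthogonal with nonzero norms, and $e^{-\ka}E_\ka$ depends only on
the integers $\lfloor\ip{\ka,\alpha^\vee}\rfloor$. With
$\hat E_\ka:=E_\ka/(E_\ka,E_\ka)$ we have, for dominant $\ka$,
\begin{equation}\label{Eq_Ewall}
e^{-\eps}\hat E_\ka\in\hat E_{\ka-\eps}
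+\sum_{\mu\in W\ka\setminus\{\ka\}}\K\,E_{\mu-\eps}.
\end{equation}
\end{lemma}
\begin{proof}
Move all reflections in $\sY^\nu$ to the right. What remains is the
translation $e^\ka\mapsto q^{-\ip{\nu,\ka}}e^\ka$ followed by one operator for
each tangent weight $q^ke^{-\beta}$ of the cell, where $\beta>0$. By
\eqref{Eq_T} this operator multiplies $e^\ka$ by $1$ if
$\ip{\ka,\beta^\vee}\geq0$ and by $t$ otherwise, and adds lower terms. The
eigenvalues are distinct, so existence, uniqueness, orthogonality and the
dependence on $\ka$ follow. The norms equal $1$ at $t=1$.

Only those $E_{\mu-\eps}$ with $\mu$ in the convex hull of $W\ka$ can occur in
$e^{-\eps}\hat E_\ka$. Now $e^\eps E_{\mu-\eps}$ is supported in the convex
hull of $W\mu$. Its scalar product with $\hat E_\ka$ is therefore $0$ if
$\mu\notin W\ka$ and $1$ if $\mu=\ka$. This is \eqref{Eq_Ewall}.
\end{proof}

Let $Z_0$ be the family $L^+V\times(G/B)^\sigma$, with $\cN=\cL_\la$ for a
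dominant $\la\in P$. Integration over $(G/B)^\sigma$ is the operator
$\sum_{w\in W}t^{-\ell(w)}\sT_w$, a multiple of the orthogonal projection onto
the $W$-invariants. Since $(\hat E_\la,P_\la)=1$, the projection of
$\hat E_\la$ is $P_\la/(P_\la,P_\la)$. Hence
\begin{equation}\label{Eq_b}
b_\la=\ip{Z_0}(\hat E_\la)/\vol Z_0.
\end{equation}

\section{Vanishing integrals}\label{Sec_van}
Here we show that $\ip{Z}(E_\ka)$, for dominant $\ka$ and arbitrary $Z$, is
determined by finitely many values. Call $a\in LA$ \emph{deep} if $Ia=B^+a$.

\begin{lemma}\label{Lem_deep}
If $a$ is deep then so is $z^\nu a$, the leading coefficients of the $f_\la$
are $I$-eigenfunctions on $Ia$, and the stabiliser of $a$ in $I$ is an
extension of $T_1:=S\cap T_0$ by a pro-unipotent group. Moreover, let $x=ua$
range over a bounded subset of $LX$ on which $\val$ is constant. If $\nu$ is
sufficiently dominant then $z^\nu a$ is deep and $z^\nu x\in Iz^\nu a$.
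\end{lemma}
\begin{proof}
The Iwahori factorisation gives $Iz^\nu\subseteq B^+z^\nu K_\nu$, where
$K_\nu\subseteq I$ lies in a congruence subgroup whose level grows with $\nu$.
Together with $z^\nu B^+\subseteq B^+z^\nu$ this proves the first claim. The
leading coefficients are units on the orbit $Ia$, hence eigenfunctions. So the
image in $S$ of the stabiliser lies in $T_1$, and $T_1$ does fix $a$.

The components $u$ and $a$ are regular functions of $x$ divided by a power of
an $f_\la$, so they have bounded poles. Thus $z^\nu uz^{-\nu}\in B^+$ for large
$\nu$. For the same reason $K_\nu a\subseteq B^+a$.
\end{proof}

Let $a$ be deep, and suppose that the preimage of $Ia$ in $LV\times\Fl$ is not
empty. It is then a single $LH$-orbit. For $\ka\in\fa$ the leading coefficient
of $f_{m\ka}$ identifies $\cL_{m\ka}$ on this orbit with the trivial bundle of
weight $q^{\ip{\val a,m\ka}}$. So a family over $Ia$ with a rank-one local
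system of finite order is a family of every type $\ka\in\fa$ at once. We write
$Z\equiv Z'$ if $\ip{Z}=\ip{Z'}$ for all these types.

Choose a point $p$ of the orbit. Its stabiliser $\Sigma$ in
$(LH)^\circ\rtimes\Gm$ is bounded. After moving $p$ we may assume that
$\Sigma\subseteq\cP\rtimes\Gm$ for a parahoric subgroup $\cP\supseteq I_H$
\cite[Appendix]{PR08}. By Lemma~\ref{Lem_deep},
$\pi_0(\Sigma)=\pi_0(T_1')$, where $T_1'$ is the kernel of
$T_1\to\pi_0(LH)$; this group is the same for $a$ and $z^\nu a$. For a
character $\psi$ of $\pi_0(\Sigma)$ let $Z_{a,\psi}$ be the family $\cP p$ with
the local system $\psi$, divided by $\vol(\cP p)$.

\begin{lemma}\label{Lem_ref}
Every family $Z$ over $Ia$ satisfies $Z\equiv\sum_\psi m_\psi Z_{a,\psi}$ with
$m_\psi\in t^{\codim Z}\Z[[t]]$. Furthermore
$Z_{a,\psi}*\nu\equiv Z_{z^\nu a,\psi}$.
\end{lemma}
\begin{proof}
Using elements of length zero we may assume that $Z$ maps to $(LH)^\circ p$.
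Let $\mathcal{W}$ be the set of $(\xi,h)\in Z\times(LH)^\circ$ such that $h$
carries the image of $\xi$ into $\cP p$. The group $I_H$ acts freely on
$\mathcal{W}$ on the left of $h$, and also diagonally on $\xi$ and the right of
$h$. Since $h$ is bounded it meets finitely many cells $I_HwI_H$. Applying
Lemma~\ref{Lem_basic}(4) to each cell gives
$I_H\backslash\mathcal{W}\equiv\mathcal{W}/I_H$.

The first quotient is a bundle over $Z$ with fibre the flag variety
$I_H\backslash\cP$. The second is a homogeneous bundle over $\cP p$, say with
fibre $F$. So Lemma~\ref{Lem_basic}(3) gives the first claim, with
\[
m_\psi=\chi(F,\cE)^\psi\vol(\cP p)/\chi(I_H\backslash\cP),
\]
where $\cE$ is the local system of $Z$. The order in $t$ follows by counting
dimensions.

As $a$ is deep, the unipotent part of its stabiliser is transitive on $I/B^+$.
Hence $Z_{a,\psi}*\nu$ is a single $\cP$-orbit over $Iz^\nu a$, whose
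stabiliser again has reductive part $T_1'$. For this family $F$ is a flag
bundle over an affine space. Only the character $\psi$ occurs, and its
coefficient is the volume $1$.
\end{proof}

Let $Z$ be any family of type $\ka\in\fa$. Let $\hat Z\to Z$ be the bundle with
fibre $I/B^+$ obtained by lifting $gI$ to $gB^+$, and let $\hat Z(\theta)$ be
the locus where $\val(g^{-1}v)=\theta$. There the leading coefficient of
$f_{m\ka}$ makes $\cN$ into a local system. Put
\[
\zeta(Z;y):=\sum_\theta y^\theta\vol(\hat Z(\theta),\cN).
\]
The sum converges $t$-adically, because the codimension of the locus where an
$f_\la$ vanishes to high order tends to infinity \cite{DL99,Sebag04}. We have
$\zeta(Z*\nu;y)=y^{-\nu}\zeta(Z;y)$ and
$\zeta(Z_0;y)=\zeta_\la(y)\vol Z_0$.

The group generated by $(L^+T)^\circ$ and the $z^\nu$ has finitely many orbits
on $LA$. Choose deep representatives, and let $Z_1,\dots,Z_N$ be all the
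resulting families $Z_{a,\psi}$. Write $\theta_j$ for the valuation of $Z_j$
and $v_j$ for its volume with coefficients in $\psi$.

\begin{proposition}\label{Prop_red}
Let $Z$ be a family of type $\ka\in\fa$, with $\ka$ dominant. There are
$m_{\theta,j}\in t^{\codim Z}\Z[[t]]$, tending to zero $t$-adically and
vanishing if $\hat Z(\theta)$ is empty, such that
\begin{equation}\label{Eq_red}
\Phi(Z)=\sum_{\theta,j}m_{\theta,j}\,q^{\ip{\theta-\theta_j,\ka}}\,\Phi(Z_j)
\end{equation}
both for $\Phi=\ip{\cdot}(E_\ka)$ and for $\Phi=\zeta(\cdot\,;q^\ka)$. Moreover,
$b_\la=0$ if $\la\notin\fa$.
\end{proposition}
\begin{proof}
In both cases $\Phi(Z)=q^{\ip{\nu,\ka}}\Phi(Z*\nu)$. Both functionals also
respect $\equiv$, the second by Lemma~\ref{Lem_basic}(2). The variety $Z*\nu$ is
a truncation of $\hat Z$. Fix $n$, and choose finitely many $\theta$ so that the
complement of the $\hat Z(\theta)$ has codimension at least $n$. For large
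$\nu$ these pieces descend to $Z*\nu$. By Lemma~\ref{Lem_deep} they lie over
orbits $Iz^{\nu'}a$, where $a$ is one of our representatives, so
Lemma~\ref{Lem_ref} expresses them through the $Z_j*\nu'$. By
Lemma~\ref{Lem_basic}(1) the complement contributes $O(t^{n-c})$, where $c$
depends only on $E_\ka$. The coefficients do not change when $\nu$ is increased,
and $n\to\infty$ gives \eqref{Eq_red}.

If the dominant weight $\la\in P$ is not in $\fa$, choose $\nu$ and $\nu'$
which agree on $\La$ but not on $\la$. Then $z^\nu a=z^{\nu'}a$, and so
$Z_j*\nu\equiv Z_j*\nu'$. Comparing eigenvalues gives $\ip{Z_j}(E_\la)=0$ for
all $j$. The argument above, for type $0$, then gives $\ip{Z_0}(E_\la)=0$.
\end{proof}

\section{Wall-crossing}\label{Sec_wall}
For dominant $\ka\in\fa$ put
$u_j(\ka):=q^{-\ip{\theta_j,\ka}}\ip{Z_j}(\hat E_\ka)$. By
Proposition~\ref{Prop_red}, a scalar $c(\ka)$ satisfies
\begin{equation}\label{Eq_S}
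\ip{Z}(\hat E_\ka)=c(\ka)\,\zeta(Z;q^\ka)
\quad\text{for all $Z$ of type $\ka$}
\end{equation}
if and only if $u_j(\ka)=c(\ka)v_j$ for all $j$. By
Lemma~\ref{Lem_basic}(2) this holds at $\ka=0$ with $c(0)=1$. We shall prove it
for all $\ka$ and compute $c(\ka)$.

\subsection{The jump at a wall}
Let $Z$ be a smooth family over a deep orbit of valuation $\theta_0$. For
$\eta\in\La^\sigma\cap\cC$ the coefficient $\varphi_\eta$ of
$z^{\ip{\theta_0,\eta}}$ in $f_\eta$ is a regular section on $\bar Z$, with no
zeros on $Z$. As $\ka$ varies, $\bar\cN$ therefore changes through the integer
parts of finitely many affine functions of $\ka$, whose linear parts are
nonnegative on $\cC$. With Lemma~\ref{Lem_E} this shows that the $u_j$ are
\emph{step functions}: they are locally constant off a locally finite family of
rational hyperplanes, and $u_j(\ka+\eps)=u_j(\ka)$.

Now pass from $\ka$ to $\ka-\eps$, and let $\varphi:=\varphi_\eta$ for a
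multiple $\eta$ of $\eps$. Then $\bar\cN$ acquires a simple pole along each
boundary component $\partial_i$ on which $\varphi$ vanishes and across which
$\cN$ extends as a root of $\cL_{m\ka}$. For a set $K$ of such components let
$\partial_K^\circ$ be the corresponding open stratum, a family of type $\ka$.
Expand $\mathcal{O}(\sum_i\partial_i)=
\prod_i(1+\mathcal{O}(\partial_i)|_{\partial_i})$ in K-theory and use the
residue sequences. This gives
\begin{equation}\label{Eq_J}
q^{\ip{\theta_0,\eps}}\ip{Z}(e^{-\eps}f)=\ip{J}(f),\qquad
J:=\sum_K(1-t^{-1})^{|K|}\,\partial_K^\circ.
\end{equation}
The term $K=\emptyset$ is $Z$. On the other terms $\val-\theta_0$ is positive
on $\cC^\circ$. Wherever $\cL_{m\ka}$ is trivialised, $J$ is the class of the
Hodge module obtained from the local system $\cN$ by extending by zero to
$\{\varphi\neq0\}$ and then by direct image across $\{\varphi=0\}$.

Fix a regular $\nu$ and an index $j$. Let $J_n$ be the combination
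\eqref{Eq_J} for $Z=Z_j*n\nu$, so that $\theta_0=\theta_j-n\nu$, and put
$\xi_n(y):=y^{-\theta_0}\zeta(J_n;y)$. This series has coefficients in
$\Z[[t]]$ and depends on $\ka$ only modulo $\La^\sigma$. By \eqref{Eq_Ewall},
if $\ka$ and $\ka-\eps$ are dominant then
\begin{equation}\label{Eq_asy}
q^{-\ip{\theta_0,\ka}}\ip{J_n}(\hat E_\ka)=u_j(\ka-\eps)
+\sum_{\mu\in W\ka\setminus\{\ka\}}A_\mu
\big(q^{\ip{\nu,\ka-\mu}}t^{n_\mu}\big)^n,
\end{equation}
where $A_\mu$ is independent of $n$ and $1\leq n_\mu\leq\ell(z^\nu)$.

\subsection{An Euler product}
The next result is the heart of the proof. It shows that the jump sees only the
untwisted arcs, and that it does not mix the local systems $\psi$. Define
\[
R_\ka(y):=\prod\bigg(\frac{1-t^jy^\theta}{1-t^{j-1}y^\theta}
\bigg)^{e(i,j,\theta)},
\]
the product being over all $(i,j,\theta)$ such that $\ip{\theta,\ka}$ is an
integer congruent to $i$ modulo $r$.

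\begin{proposition}\label{Prop_Euler}
The constant term of $\xi_n(y)R_\ka(y)$ is $v_j$. For each $\theta\neq0$ the
coefficient of $y^\theta$ vanishes when $n$ is large.
\end{proposition}
\begin{proof}
The constant term comes from $K=\emptyset$. For the others we count Laurent
polynomial loops in two ways.

Call $a\in LA$ monomial if every $f_\la(a)$ is a monomial in $z$. For such $a$
let $Y_a$ be the ind-scheme of twisted loops $x\in X(\C[z,z^{-1}])$ whose
expansion at $\infty$ is $ba$, for some $b\in B(\C[[z^{-1}]])$ with
$b(\infty)=1$. Let $Y_\theta$ be the union of the $Y_a$ with $\val a=\theta$.
For a family $Z$ let $Z^\flat$ be the quotient by $I_H$ of its pullback to
$LV\times LG$, so that $Z^\flat$ maps $I$-equivariantly to $LX$. Let
$\tilde Y_a$ and $\tilde Y_\theta$ be the fibre products over $LX$ of
$\bar Z^\flat$ with $Y_a$ and $Y_\theta$, where $Z=Z_j*n\nu$. The leading
coefficient of $f_{m\ka}$ at $\infty$ trivialises $\cL_{m\ka}$ there, so
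$\chi(\tilde Y_\theta,J_n)$ is defined.

\emph{Contraction.} As $G/H$ is affine, the map $I_H\backslash LG\to
L(H\backslash G)$ is ind-proper. Hence $\tilde Y_a$ is proper over a closed
subscheme of $Y_a$ on which the poles are bounded, that is, over an affine
scheme of finite type.

The map $Y_a\to I\backslash LX$ is formally smooth. Indeed, a point of $Y_a$
lifts along a square-zero extension to a twisted Laurent polynomial loop, since
$X$ is smooth and affine. The algebra $\mathfrak b$ is infinitesimally
transitive on $X^\circ$. So we may correct the lift by a twisted element of
$\mathfrak b[z]$ to meet the condition at $\infty$, and then by one of
$z^{-1}\mathfrak b[z^{-1}]$ to match a given germ at $0$ modulo
$\mathfrak b[[z]]$. It follows that the boundary of $\bar Z$ pulls back to a
normal crossing divisor in the smooth scheme $\tilde Y_a$. Thus $J_n$ is the
class of a direct image from $\{\varphi\neq0\}$, and so is its proper image
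$\mathcal{F}$ on $Y_a$.

Let $\theta\neq\theta_0$ with $\theta-\theta_0$ fixed. We may assume that
$\theta-\theta_0$ is positive on $\cC^\circ$, as otherwise $\tilde Y_\theta$ is
empty. For large $n$ the valuation $\theta$ lifts to an antidominant rational
cocharacter $\tilde\theta$ of $S$. The action
$x(z)\mapsto\tilde\theta(c)x(cz)$ contracts $Y_a$ to the point $a$ as
$c\to\infty$, and $\mathcal{F}$ is equivariant. By the contraction principle
\cite{Braden03}, $H_c^*(Y_a,\mathcal{F})$ is the costalk of $\mathcal{F}$ at
$a$. This is zero because $\varphi(a)=0$. Hence
\begin{equation}\label{Eq_zero}
\chi(\tilde Y_\theta,J_n)=0.
\end{equation}

\emph{Local factors.} Let $\Xi_\theta$ be the set of twisted loops $ua$ with
$u\in U(\C[z^{-1}])$, $u(\infty)=1$ and $a$ monomial of valuation $\theta$. It
meets once each orbit of the pro-unipotent radical of $B^+$ on
$\{\val=\theta\}$. Owing to the factor $t^{-\delta}$, the volume of a family is,
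up to a constant, the integral of the class of the fibre of $Z^\flat\to LX$
against the eigenform of $X$. On $U\times A$ this form is $f_\rho$ times the
product of the invariant forms, for some $\rho\in\La^\sigma$. By the change of
variables formula over $\C((z^r))$ \cite{Sebag04},
\begin{equation}\label{Eq_local}
\vol(\hat Z(\theta),\cN)=c_0\,t^{\ip{\theta,\rho}/r}\,
\chi(Z^\flat|_{\Xi_\theta},\cN),
\end{equation}
with $c_0\neq0$ independent of $Z$ and $\theta$.

For an untwisted loop $a$ in $A$ of valuation $\gamma$, let $S_\gamma$ be the
variety of $u\in U(\C[[z]])\backslash U(\C((z)))$ for which $ua$ is an arc of
$X$. The group $T(\C[[z]])$ permutes these $a$ transitively, with connected
stabilisers by \eqref{Eq_hyp}. So the cohomology of $S_\gamma$ is canonically
independent of $a$. The untwisted case of \eqref{Eq_local} says that $\bZ$ is
the $\sigma$-equivariant generating function of the
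$t^{\ip{\gamma,\rho}}\chi(S_\gamma)$. In particular its coefficients are
polynomials in $t$.

\emph{Factorisation.} A point of $Y_\theta$ is an equivariant rational map to
$U\times A$. Its second component is $a_0\prod_{p\neq0}(1-z/p)^{\gamma_p}$,
where $a_0$ is monomial, $\gamma_{\omega p}=\sigma\gamma_p$ and
$\val a_0+\sum_p\gamma_p=\theta$. Its first component is determined by its
polar parts, which may be chosen independently at $0$ and at one point of each
orbit $\{\omega^kp\}$. Regularity at $p$ means that the polar part lies in
$S_{\gamma_p}$. At $0$ the product over $p$ lifts to the pro-unipotent radical
of $L^+T$, so by equivariance it may be dropped. Finally, the leading
coefficients of $f_{m\ka}$ at $0$ and $\infty$ differ by
$\pm\prod_pp^{\ip{\gamma_p,m\ka}}$. Therefore
\[
c_0\sum_\theta t^{\ip{\theta,\rho}/r}y^\theta\chi(\tilde Y_\theta,J_n)
=\zeta(J_n;y)\,\Pi(y),
\]
where $\Pi$ is the Euler product over the curve $\Gm/\ip{\omega}$ whose local
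factor is $\bZ$, with the coefficient of $y^\theta$ twisted by the Kummer
system $p^{\ip{\theta,\ka}}$.

The plethystic logarithm of such a product is obtained by applying $\chi$ on
the curve to the plethystic logarithm of the local factor
\cite{Bilu23,Getzler95}. By \eqref{Eq_Z} the latter is
$\sum e(i,j,\theta)s^it^jy^\theta$. The term $s^iy^\theta$ gives a rank-one
local system on $\Gm/\ip{\omega}$, which is trivial exactly when
$\ip{\theta,\ka}\in i+r\Z$. Its class is $t^{-1}-1$ in that case and $0$
otherwise. Thus $\Pi=R_\ka$, and \eqref{Eq_zero} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm}}
\emph{Crossing one wall.} Let $\ka\in\cC^\circ$ and assume \eqref{Eq_S} at
$\ka-\eps$. We claim that it holds at $\ka$, with
\begin{equation}\label{Eq_rec}
c(\ka)=c(\ka-\eps)\,R_\ka(q^\ka).
\end{equation}
Define $c(\ka)$ by this formula, let $\Phi(Z)$ be the difference of the two
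sides of \eqref{Eq_S}, and put $\phi_j:=q^{-\ip{\theta_j,\ka}}\Phi(Z_j)$.
Suppose that some $\phi_j$ is nonzero. Let $t^k$ be the lowest power of $t$
occurring in any of them, and choose $j$ so that the coefficient of $t^k$ has
the least order in $q$. Applying \eqref{Eq_red} to the terms of \eqref{Eq_J}
shows that $q^{-\ip{\theta_0,\ka}}\Phi(J_n)$ is $\phi_j$ plus a combination of
$\phi_1,\dots,\phi_N$, whose coefficients involve only positive powers of $q$
and nonnegative powers of $t$. So its coefficient of $t^k$ has the same finite
order in $q$ for every $n$. But by \eqref{Eq_asy} and
Proposition~\ref{Prop_Euler} this order tends to infinity. Hence all $\phi_j$
vanish, as claimed.

\emph{The cone.} Since the $u_j$ are step functions, induction along rays from
the origin gives \eqref{Eq_S} on $\cC^\circ$, with $c(\ka)\neq0$. It extends to
$\cC$ because $u_j(\ka+\eps)=u_j(\ka)$.

If $e(i,j,\theta)\neq0$, then by \eqref{Eq_rec} the function $c$ jumps across
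every hyperplane $\ip{\theta,\ka}=k$ with $0<k\equiv i$. (Modulo any power of
$t$ the product \eqref{Eq_Z} is finite, so this can be read off at a
sufficiently general point of the hyperplane.) A fixed segment from $0$ to
$\ka_1\in\cC^\circ$ meets only finitely many walls. This bounds
$\ip{\theta,\ka_1}$, so only finitely many $\theta$ occur. Each occurs with
finitely many $j$, because the coefficients of $\bZ$ are polynomials in $t$.
This proves the first assertion of the theorem.

Multiplying the jumps \eqref{Eq_rec} along a ray shows that $c(\ka)$ is the
product in \eqref{Eq_main} for $\ka\in\cC^\circ$, and hence for $\ka\in\cC$.
Now \eqref{Eq_main} follows from \eqref{Eq_b} and from \eqref{Eq_S} with
$Z=Z_0$.

\emph{Outside the cone.} The codimension-one components of the sets $M_\theta$
correspond to the $B$-stable prime divisors of $X$, which are rational
varieties. So the coefficient of $t$ in $\bZ$ is the permutation representation
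on these divisors. In particular $e(i,1,\theta)\geq0$. Thus $1/R_\ka(y)$ is a
power series in $t$ with polynomial coefficients, and it vanishes at $y=q^\ka$
if $\ka$ is on the boundary of $\cC$.

For $\ka\in\cC^\circ$, equations \eqref{Eq_S}, \eqref{Eq_asy} and
\eqref{Eq_rec} show that at $y=q^\ka$ the sequence $\xi_n(y)-v_j/R_\ka(y)$ is
annihilated by
\[
\prod_{w\in W}\prod_{k=1}^{\ell(z^\nu)}\big(\mathsf{S}-t^ky^{\nu-w\nu}\big),
\]
where $\mathsf{S}$ shifts $n$ by one. The sequence depends only on the class of
$\ka$ modulo $\La^\sigma$, and the points $q^\ka$ with $\ka\in\cC^\circ$ in a
given class are Zariski dense. So the recurrence holds identically in $y$.
Therefore $\xi_n(y)\to v_j/R_\ka(y)$ in the $t$-adic topology, for every
$\ka\in\fa$.

Suppose now that $\ka$ and $\ka-\eps$ are merely dominant, and that
\eqref{Eq_S} holds at $\ka$. Letting $n\to\infty$ in \eqref{Eq_asy} gives
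\eqref{Eq_S} at $\ka-\eps$, with $c(\ka-\eps)=c(\ka)\cdot(1/R_\ka)(q^\ka)$. If
$\la\in\fa\setminus\cC$ is dominant, descend to $\la$ from $\cC^\circ$ along
the ray $\la+\Q_{\geq0}\eps$. The scalar $c$ becomes zero on leaving $\cC$, so
$b_\la=0$. The case $\la\notin\fa$ is in Proposition~\ref{Prop_red}.\qed

\section{Littlewood identities}\label{Sec_ex}
\subsection{Proof of Corollary~\ref{Cor}}
Take $G=\mathrm{Spin}_8$ with its triality $\sigma$, $H=G^\sigma=\mathrm{G}_2$
and $V=0$. By \cite{Kramer79} the variety $G/H$ is spherical, and its weight
monoid is generated by the highest weights of the three eight-dimensional
representations. So $\La$ is saturated, which gives \eqref{Eq_hyp}, and
$\cC=\Q_{\geq0}\varpi$. Let $f_1,f_2,f_3$ be the corresponding sections. In
$\bZ$ we let $y$ mark $\ord(f_1f_2f_3)$, and in $\zeta_\la$ we let it mark
$\ord f_1$. For $\la=n\varpi$ the substitution is then $y=q^n$ in both cases.

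The flag variety is a product of three $\mathbb{P}^1$-bundles over the variety
$\mathcal{G}$ of isotropic planes in $\C^8$, and $f_i$ is a fibrewise linear
form on the $i$th of them. It vanishes identically over the variety $D_i$ of
isotropic planes for the $i$th copy of $\mathrm{Spin}_7$. The $D_i$ are smooth
of codimension two, and any two meet transversally in $C:=\mathcal{G}^\sigma$.
The order of $f_i$ along an arc is the order of contact with $D_i$ plus an
independent term with generating function
\begin{equation}\label{Eq_P1}
\frac{1-t^2y}{(1+t)(1-ty)}.
\end{equation}

Put $\tau:=t^2$. The Poincar\'e polynomials show that the volumes of
$\mathcal{G}$, $D_i$ and $C$ are proportional to $(1+\tau)^2$, $\tau(1+\tau)$
and $\tau^2$. With the same constant, the trace of $\sigma$ for $\mathcal{G}$ is
$1-\tau+\tau^2$. Near $C$ the $D_i$ are three linear subspaces in suitable
coordinates. So the normalised generating function of the total order of
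contact is
\[
1+\frac{3\tau y}{1-\tau y}+\frac{\tau^2y^3}{1-\tau^2y^3}
\bigg(1-2\tau+\frac{3\tau(1-\tau)y}{1-\tau y}\bigg)
=\frac{(1+\tau y)^3}{1-\tau^2y^3}.
\]
Only arcs whose three orders of contact agree contribute to the trace of
$\sigma$, which is
\[
1+\frac{(1+\tau)\tau^2y^3}{1-\tau^2y^3}=\frac{1+\tau^3y^3}{1-\tau^2y^3}.
\]
The same holds for $\sigma^2$. Including the three factors \eqref{Eq_P1}, which
$\sigma$ permutes, we obtain
\[
\bZ=\frac1{1-t^4y^3}\prod_{i=0}^2\frac{1-s^it^4y^2}{1-s^ity}.
\]
Hence the product in \eqref{Eq_main} equals
\[
\frac{(qt;q)_n\,(qt^3;q)_{2n}\,(q^3t^4;q^3)_n}
{(q;q)_n\,(qt^4;q)_{2n}\,(q^3t^3;q^3)_n}.
\]

The eigenvalues of $\sigma$ on the normal bundle of $C$ are $\omega$ and
$\omega^2$, each twice. A twisted arc therefore has order of contact
$1,2,4,5,\dots$ with $C$, with probabilities $(1-\tau)\tau^k$ for
$k=0,1,2,\dots$. No eigenvector is tangent to a $D_i$, so this is also the order
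of contact with each $D_i$. The leading coefficient of $f_1$ trivialises
$\cE_\la$. Thus
\[
\zeta_{n\varpi}(y)=\frac{(1-\tau)(y+\tau y^2)}{1-\tau^2y^3}\cdot
\frac{1-t^2y}{(1+t)(1-ty)}
=\frac{(1-t)\,y\,(1-t^4y^2)}{(1-ty)(1-t^4y^3)}.
\]
At $y=q^n$, Theorem~\ref{Thm} shows that $b_{n\varpi}$ is the coefficient in the
corollary, and that all other $b_\la$ vanish. By the definition of $b_\la$,
\[
\sum_\la b_\la P_\la=\frac{\CT(1/\Omega(\mathfrak g))}
{\CT(1/\Omega(\mathfrak h))}\cdot
\frac{\Omega(\mathfrak g)}{\Omega(\mathfrak h)}.
\]
The second factor is the product over the short roots. By the
Macdonald--Cherednik constant term identity \cite[\S5.8]{Macdonald03} the first
is
\[
\frac{(t,qt^3;q)_\infty\,(q^3,t^4;q^3)_\infty}
{(q,t^4;q)_\infty\,(t,q^3t^3;q^3)_\infty},
\]
which is the stated constant.\qed

\subsection{Partitions with empty $2$-core}\label{Sec_2core}
Take $G=H=\mathrm{GL}_n\times\mathrm{GL}_n$, let $\sigma$ interchange the
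factors, and let $V^*$ be the $n\times n$ matrices, on which $\sigma$ acts by
transposition. Without the twist this is the setting of \eqref{Eq_Cauchy}. With
it, the $P_\la$ are the ordinary Macdonald polynomials and
$\overline{\Omega(V)}$ is the right-hand side of \eqref{Eq_LRW}. The $f_\la$
are monomials in the leading principal minors $\Delta_i$, and $\zeta_\la$
depends only on $\la$ modulo $2$. In $\bZ$ let $y_i$ mark
$\ord(\Delta_i/\Delta_{i-1})$, so that the substitution is $y_i=q^{\la_i}$.

The values of $\bZ$ at $s=1$ and $s=-1$ are known. Consider integral matrices
over a local field with residue field of size $1/t$, and put $\tau=t$; or
consider Hermitian matrices over its unramified quadratic extension, and put
$\tau=-t$. Let $x_i:=\tau^{n-i}y_i$, and write $P_\mu(x;\tau)$ for the
Hall--Littlewood polynomials. By \cite[Ch.~V]{Macdonald95} and
\cite{Hironaka99} respectively, the integral of
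$\prod_iy_i^{\ord(\Delta_i/\Delta_{i-1})}$ over the matrices with elementary
divisors $\mu$ is a constant times
\[
t^{|\mu|}\tau^{\sum_i(i-1)\mu_i}P_\mu(x;\tau)
\prod_{i<j}\frac{1-tx_i/x_j}{1-t\tau^{-1}x_i/x_j}.
\]
The factors in front of the product sum to $\prod_i(1-tx_i)^{-1}$
\cite[\S III.4]{Macdonald95}. Katz's theorem \cite[Appendix]{HRV08}, applied to
the truncated $M_\theta$ and to their quotients by $\sigma$, turns these
polynomial point counts into Hodge polynomials. With $\tau:=st$ we find
\[
\bZ=\prod_{i<j}\frac{1-t\tau^{j-i}y_i/y_j}{1-t\tau^{j-i-1}y_i/y_j}
\prod_i\frac1{1-t\tau^{n-i}y_i}.
\]

The boxes in row $i$ with leg length $j-i$ are those with
$\la_i-\la_j\leq a<\la_i-\la_{j+1}$. Theorem~\ref{Thm} therefore reads
\[
b_\la=\zeta_\la(q^\la)\prod_{a+l\text{ odd}}
\frac{1-q^{a+1}t^{l+1}}{1-q^{a+1}t^l}.
\]
Divide the coefficient of $P_\la$ in \eqref{Eq_LRW} by this product. Each run
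of boxes telescopes, while the $d_i$ and the emptiness of the $2$-core depend
only on $\la$ modulo $2$. So the quotient is $g_\la(q^\la)$, where $g_\la(y)$ is
a rational function of $y$ and $t$ depending only on $\la$ modulo $2$.

Albion's theorem \cite[Theorem~1.1]{Albion21} is \eqref{Eq_LRW} for $t=q$. It
says that $\zeta_\la(y)-g_\la(y)$ vanishes at $y=t^\mu$ for every partition
$\mu$ congruent to $\la$. If this series were nonzero, then for large $\mu$ in
a general direction one of its terms would have lower order in $t$ than all
the others. Hence $\zeta_\la=g_\la$, which is \eqref{Eq_LRW} for all $q$ and
$t$. In particular, $\la$ has empty $2$-core precisely when the character
integral $\zeta_\la$ over ramified Hermitian matrices is nonzero.

\begin{thebibliography}{99}

\bibitem{Albion21}
S. P. Albion, \emph{Proof of some Littlewood identities conjectured by Lee,
Rains and Warnaar}, arXiv:2108.12766.

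\bibitem{AMSS19}
P. Aluffi, L. C. Mihalcea, J. Sch\"urmann and C. Su, \emph{Motivic Chern
classes of Schubert cells, Hecke algebras, and applications to Casselman's
problem}, arXiv:1902.10101.

\bibitem{BZSV24}
D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands
duality}, arXiv:2409.04677.

\bibitem{Bilu23}
M. Bilu, \emph{Motivic Euler products and motivic height zeta functions},
Mem. Amer. Math. Soc. \textbf{282} (2023).

\bibitem{Braden03}
T. Braden, \emph{Hyperbolic localization of intersection cohomology},
Transform. Groups \textbf{8} (2003), 209--216.

\bibitem{BFGM02}
A. Braverman, M. Finkelberg, D. Gaitsgory and I. Mirkovi\'c,
\emph{Intersection cohomology of Drinfeld's compactifications},
Selecta Math. \textbf{8} (2002), 381--418.

\bibitem{BFS14}
A. Braverman, M. Finkelberg and J. Shiraishi, \emph{Macdonald polynomials,
Laumon spaces and perverse coherent sheaves}, Contemp. Math. \textbf{610}
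(2014), 23--41.

\bibitem{BLV86}
M. Brion, D. Luna and Th. Vust, \emph{Espaces homog\`enes sph\'eriques},
Invent. Math. \textbf{84} (1986), 617--632.

\bibitem{CS80}
W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic
groups II}, Compositio Math. \textbf{41} (1980), 207--231.

\bibitem{DL99}
J. Denef and F. Loeser, \emph{Germs of arcs on singular algebraic varieties and
motivic integration}, Invent. Math. \textbf{135} (1999), 201--232.

\bibitem{FRW18}
L. M. Feh\'er, R. Rim\'anyi and A. Weber, \emph{Motivic Chern classes and
K-theoretic stable envelopes}, arXiv:1802.01503.

\bibitem{Getzler95}
E. Getzler, \emph{Mixed Hodge structures of configuration spaces},
arXiv:alg-geom/9510018.

\bibitem{HRV08}
T. Hausel and F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character
varieties}, with an appendix by N. M. Katz, Invent. Math. \textbf{174} (2008),
555--624.

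\bibitem{Hironaka99}
Y. Hironaka, \emph{Spherical functions and local densities on hermitian forms},
J. Math. Soc. Japan \textbf{51} (1999), 553--581.

\bibitem{KW21}
J. Koncki and A. Weber, \emph{Twisted motivic Chern class and stable
envelopes}, arXiv:2101.12515.

\bibitem{KW23}
J. Koncki and A. Weber, \emph{Hecke algebra action on twisted motivic Chern
classes and K-theoretic stable envelopes}, arXiv:2301.12746.

\bibitem{Kramer79}
M. Kr\"amer, \emph{Sph\"arische Untergruppen in kompakten zusammenh\"angenden
Liegruppen}, Compositio Math. \textbf{38} (1979), 129--153.

\bibitem{LRW20}
C.-h. Lee, E. M. Rains and S. O. Warnaar, \emph{An elliptic hypergeometric
function approach to branching rules}, SIGMA \textbf{16} (2020), 142.

\bibitem{Macdonald95}
I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed.,
Oxford University Press, 1995.

\bibitem{Macdonald03}
I. G. Macdonald, \emph{Affine Hecke Algebras and Orthogonal Polynomials},
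Cambridge University Press, 2003.

\bibitem{OS22}
A. Okounkov and A. Smirnov, \emph{Quantum difference equation for Nakajima
varieties}, Invent. Math. \textbf{229} (2022), 1203--1299.

\bibitem{PR08}
G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag
varieties}, with an appendix by T. Haines and M. Rapoport, Adv. Math.
\textbf{219} (2008), 118--198.

\bibitem{Rains05}
E. M. Rains, \emph{$\mathrm{BC}_n$-symmetric polynomials}, Transform. Groups
\textbf{10} (2005), 63--132.

\bibitem{RV07}
E. M. Rains and M. Vazirani, \emph{Vanishing integrals of Macdonald and
Koornwinder polynomials}, Transform. Groups \textbf{12} (2007), 725--759.

\bibitem{RW21}
E. M. Rains and S. O. Warnaar, \emph{Bounded Littlewood identities},
Mem. Amer. Math. Soc. \textbf{270} (2021), no.~1317.

\bibitem{Sak13}
Y. Sakellaridis, \emph{Spherical functions on spherical varieties},
Amer. J. Math. \textbf{135} (2013), 1291--1381.

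\bibitem{SW22}
Y. Sakellaridis and J. Wang, \emph{Intersection complexes and unramified
$L$-factors}, J. Amer. Math. Soc. \textbf{35} (2022), 799--910.

\bibitem{Sebag04}
J. Sebag, \emph{Int\'egration motivique sur les sch\'emas formels},
Bull. Soc. Math. France \textbf{132} (2004), 1--54.

\end{thebibliography}

\end{document}
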